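\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\BB}{\mathcal B}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Poisson statistics throughout the localized phase]{Poisson eigenvalue statistics on random regular graphs throughout the localized phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pure point spectrum of the Anderson model on the regular tree is conjectured to imply Poisson eigenvalue statistics on random regular graphs. We prove this for every degree and every bounded, compactly supported single-site density. If the imaginary part of the Green function of the tree vanishes at an energy with positive density of states, then the rescaled eigenvalues converge to a Poisson process with that density as intensity. No rate of decay is assumed, so critical energies are not excluded.

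On arbitrary graphs of degree at most $K+1$ we lower the required decay rate of fractional moments from $43\ln K$ to below $\ln K$. The method also shows that the operator on the tree has no singular continuous spectrum.
\end{abstract}

\maketitle

\section{Introduction}

The spectral type of a random operator on an infinite graph is believed to determine how the eigenvalues of finite approximations are arranged on the scale of their spacing. Pure point spectrum should produce a Poisson process, and absolutely continuous spectrum the statistics of random matrices. Poisson statistics was established by Molchanov \cite{Mol} in one dimension, and by Minami \cite{Min} on $\mathbb Z^d$ when fractional moments of the Green function decay exponentially.

The regular tree of degree $K+1$ is a natural test case, because both types of spectrum occur there \cite{Aiz,Kle,AW13,AL}. Balls in the tree are dominated by their boundary and can show Poisson statistics in either regime \cite{AW06}. The conjecture is therefore posed for random regular graphs, see \cite{AW06,War}.

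The closest earlier result is due to Geisinger \cite{Gei}. He assumes that fractional moments on the finite graphs decay at a rate $\mu_s\ge43\ln K$ and obtains Poisson limits along subsequences, with unidentified intensity. He names $\mu_s>\ln K$ as the natural condition. He also states the conjectures that pure point spectrum on the tree should suffice and that the intensity should be the density of states of the tree. More recently, Liu and Lopatto \cite{LL} transferred the mobility edge of \cite{AL} to random regular graphs with Gaussian disorder. Their notion of localization averages over energy windows that do not shrink with the graph, so it does not resolve single eigenvalues. At weak disorder, GOE statistics is the subject of the preprint \cite{OAI}.

Here we prove both conjectures, and we go below $\ln K$ on general graphs. There are two difficulties. First, on an expander the boundary of a set is comparable to its volume, so the operator cannot be split into independent pieces. We avoid any decomposition. Instead we show that Poisson statistics follows once the Green function between two typical vertices is much smaller than $1/n$, where $n$ is the number of vertices. Second, at the border of the localized phase no decay is to spare, and the heuristic size of this Green function is $1/(n\ln n)$. We reach $o(1/n)$ by means of a Lyapunov function for the tree recursion that carries a logarithmic factor.

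Section~\ref{sec:main} contains the results. In Section~\ref{sec:strategy} we reduce them to two propositions and describe the rest of the article.

\section{Main results}\label{sec:main}

Fix $K\ge2$. On a graph with adjacency matrix $A$ consider
\[
H=-A+V,\qquad G(x,y;z)=\langle\delta_x,(H-z)^{-1}\delta_y\rangle,\quad z\in\C_+ .
\]
The potentials $V_x$ are independent, with a common density $\rho$ that is bounded and has compact support. The strength of the disorder is part of $\rho$. On a graph $\G_n$ with $n$ vertices, $H$ has eigenvalues $E_1,\dots,E_n$, and for fixed $E\in\R$ we set
\[
\nu_n=\sum_{j=1}^n\delta_{n(E_j-E)} .
\]

Let $G_\T$ be the Green function on the $(K+1)$-regular tree $\T$, and let $o\in\T$. Our localization assumption is that, as $\eta\downarrow0$,
\begin{equation}\label{loc}
\begin{gathered}
\im G_\T(o,o;E+i\eta)\to0\quad\text{in probability},\\
\pi^{-1}\,\E\im G_\T(o,o;E+i\eta)\to D(E)>0 .
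\end{gathered}
\end{equation}
The second limit exists for almost every $E$, and the density of states measure of the tree is $D(E)\,dE$.

\begin{theorem}\label{thm:rrg}
Let $\G_n$ be a uniformly random simple $(K+1)$-regular graph, independent of the potential, with $n(K+1)$ even. If $E$ satisfies \eqref{loc}, then $\nu_n$ converges in distribution to the Poisson process with intensity $D(E)\,dt$. More precisely, for every continuous $f\ge0$ with compact support,
\[
\E\big[e^{-\nu_n(f)}\,\big|\,\G_n\big]\to\exp\Big(-D(E)\int(1-e^{-f(t)})\,dt\Big)\quad\text{in probability.}
\]
\end{theorem}

If there is no absolutely continuous spectrum in an interval, then by Fubini's theorem the first condition in \eqref{loc} holds almost everywhere in it. This gives the conjectured statement.

\begin{corollary}
Suppose that on $\T$ the operator $H$ has almost surely no absolutely continuous spectrum in an interval $I_0$. Then the conclusion of Theorem~\ref{thm:rrg} holds for almost every $E\in I_0$ with $D(E)>0$.
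\end{corollary}

For deterministic graphs we use the hypothesis of \cite{Gei}. It requires an open interval $I_0$ and $s\in(0,1)$ such that, for all large $n$, all $x,y\in\G_n$ and all $z\in\C_+$ with $\re z\in I_0$,
\begin{equation}\label{fm}
\E|G(x,y;z)|^s\le C_se^{-\mu_sd(x,y)} .
\end{equation}

\begin{theorem}\label{thm:general}
Let $\G_n$ be simple connected graphs of degree at most $K+1$, and let $E\in I_0$. Assume \eqref{fm} with
\[
\mu_s>\max\{s,\,1-s/4\}\ln K .
\]
Then every subsequence has a further subsequence along which $\nu_n$ converges to a Poisson process whose intensity is a constant multiple of Lebesgue measure. Along the full sequence, for every bounded interval $I$,
\[
\sup_{t\ge0}\Big|\E e^{-t\nu_n(I)}-\exp\big(-(1-e^{-t})\,\E\nu_n(I)\big)\Big|\to0 .
\]
\end{theorem}

The estimates behind Theorem~\ref{thm:rrg} also show that its range is the pure point regime. The possibility of singular continuous spectrum was left open in \cite[Sec.~2.5]{AW13}.

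\begin{theorem}\label{thm:sc}
On $\T$ the operator $H$ has almost surely no singular continuous spectrum.
\end{theorem}

Let us state what is not proved. We do not treat the absolutely continuous regime, and in particular we do not show that Poisson statistics fails there. We also do not claim that the constant in Theorem~\ref{thm:general} is optimal.

\section{Strategy of proof}\label{sec:strategy}

Define the self-energy $\Sigma_x(z)$ by $G(x,x;z)=(V_x-\Sigma_x(z))^{-1}$. For $w\in\C_+$ and $z_n=E+w/n$ we consider two conditions.
\begin{itemize}
\item[(T)] $nG(x,y;z_n)\to0$ in probability, where $x,y$ are independent uniform vertices.
\item[(C)] $\frac1n\sum_x\delta_{\Sigma_x(z_n)}$ converges weakly, in probability, to a deterministic probability measure $\varkappa$ on $\R$ that does not depend on $w$.
\end{itemize}
Condition (T) is a form of Thouless' criterion \cite{Tho}, which compares couplings with the level spacing. The same scale governs the Rosenzweig--Porter model \cite{vSW}.

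\begin{proposition}\label{pro:crit}
Let $\G_n$ be deterministic simple graphs with degrees between $1$ and $K+1$. If (T) and (C) hold for a dense set of $w$, then $\nu_n$ converges to the Poisson process with intensity $D\,dt$, where $D=\int\rho\,d\varkappa$. Moreover, $\E\nu_n(I)\to D|I|$ for bounded intervals $I$.
\end{proposition}

\begin{proposition}\label{pro:rrg}
In the setting of Theorem~\ref{thm:rrg}, conditions (T) and (C) hold for all $w\in\C_+$, with $\int\rho\,d\varkappa=D(E)$. Here the probability includes the choice of the graph.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:rrg}]
Fix a countable dense set of $w$. By Proposition~\ref{pro:rrg}, every subsequence has a further one along which (T) and (C) hold conditionally on almost every sequence of graphs. Apply Proposition~\ref{pro:crit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Decreasing $\mu_s$ if necessary, we may assume $\theta=\mu_s/\ln K<1$. Splitting the sum at distance $\log_Kn$ gives
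\[
\sum_y\E|G(x,y;z)|^s\le Cn^{1-\theta}.
\]
Since $\theta>s$, this proves (T).

Since $\theta>1-s/4$, we can choose $\epsilon>0$ such that $\eta'=n^{-1/2+\epsilon}$ satisfies $\eta'^{s/2}n^{1-\theta}\to0$. Let $z'=E+i\eta'$. The resolvent identity and the Schwarz inequality give
\[
\E|G(x,x;z_n)-G(x,x;z')|^{s/2}+\E(\im G(x,x;z'))^{s/2}\le C\eta'^{s/2}n^{1-\theta}.
\]
A change of one potential alters $G(z')$ by a matrix of rank one and norm at most $2/\eta'$. By the Efron--Stein inequality, $\frac1n\sum_x\varphi(V_x,G(x,x;z'))$ therefore has variance $O(n^{-1}\eta'^{-2})$ for bounded Lipschitz $\varphi$. The variables $G(x,x)$ and $1/G(x,x)$ are tight by \eqref{weak} below. Hence (C) holds along a further subsequence of any subsequence, and Proposition~\ref{pro:crit} applies. Along it $\nu_n(I)$ converges in total variation and its mean converges, which gives the last claim.
\end{proof}

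Section~\ref{sec:general} collects standard estimates, and Section~\ref{sec:poisson} proves Proposition~\ref{pro:crit}. The proof of Proposition~\ref{pro:rrg} has two parts.

In Section~\ref{sec:tree} we show that \eqref{loc} forces a transfer operator to have leading eigenvalue at most $1/K$, and we build a Lyapunov function from its eigenfunction. This operator goes back to \cite{AAT,MF} and was used in \cite{Bap,AL}. The bound on the eigenvalue is a variant of the resonant delocalization argument of \cite{AW13}. The logarithmic factor is modelled on the derivative martingale of branching random walks \cite{BK}.

In Section~\ref{sec:leads} we cut about $n^{1/100}$ edges of the random graph and attach absorbing leads to their ends, in the spirit of \cite{MD}. The leads keep the recursion stable down to $\im z\asymp1/n$. Resampling edges and using the Ward identity is a familiar route to local laws \cite{HY,OAI}. Theorem~\ref{thm:sc} is proved in the appendix.

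Constants $C,c,\gamma>0$ may depend on $K,\rho,E,w$ and may change from line to line. We write $\br\sigma=|\sigma+i|$, which is comparable to $1+|\sigma|$ on $\overline{\C_+}$.

\section{Some general estimates}\label{sec:general}

We allow operators $H_0+V-iW$, where $H_0$ is real symmetric, $W\ge0$ is diagonal, and both are independent of $V$. Let $G$ be the resolvent at $z$ and let $\eta=\im z>0$. The matrix $G$ is symmetric and obeys the Ward identity
\begin{equation}\label{ward}
\im G=G^*(\eta+W)G=G(\eta+W)G^* .
\end{equation}
For a finite set $S$ we have $G|_S=(V_S-\Sigma_S)^{-1}$, where $\Sigma_S$ does not depend on $V_S$ and $\im\Sigma_S\ge\eta$. Let $\E_S$ be the expectation over $V_S$. Minami's estimate, in the form of \cite{GV,BHS}, reads
\begin{equation}\label{minami}
\E_S\det(\im G|_S)\le(\pi\|\rho\|_\infty)^{|S|}.
\end{equation}
We also use the weak $L^1$ bounds
\begin{equation}\label{weak}
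\p(|G(x,y)|>t)\le C/t,\qquad \p(\|\Sigma_S\|>t)\le C/t .
\end{equation}
The first is from \cite{AM}. The second holds on graphs of bounded degree when $|S|$, $W$ and $z$ are bounded; it follows from the first, applied to the graph with $S$ removed. Finally, $G(z')=(1+(z'-z)G(z'))G(z)$ implies
\begin{equation}\label{shift}
|G(x,x;z')-G(x,x;z)|\le|z-z'|\Big(1+\frac{|z-z'|}{\im z'}\Big)\|G(z)\delta_x\|^2 .
\end{equation}
This remains true for real $z$ if $G(z)$ exists.

Let $P_w(t)=\pi^{-1}\im(t-w)^{-1}$ and $P[\varphi](w)=\int\varphi P_w$. Then $\E_{\{x\}}\im G(x,x)=\pi P[\rho](\Sigma_x)$. The next lemma lets us pass to limits although $\rho$ need not be continuous.

\begin{lemma}\label{lem:ac}
On a simple graph with degrees between $1$ and $K+1$, for bounded $z$ and measurable $0\le\varphi\le1$,
\[
\E P[\varphi](\Sigma_x(z))\le C\|\varphi\|_1^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $S$ be the set of neighbours of $x$, and let $\Sigma_S$ refer to the graph with $x$ removed. Put
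\[
m(t)=z+\langle\mathbf 1,(V_S-\Sigma_S-t)^{-1}\mathbf 1\rangle ,
\]
so that $\Sigma_x=m(0)$. The function $P[\varphi](m(t))$ is nonnegative, bounded and harmonic on $\C_+$. By \eqref{ward}, $\im m(i)\ge\|V_S-\Sigma_S-i\|^{-2}$. Hence, for bounded $V_S$,
\[
\int_{-1}^1P[\varphi](m(t))\,dt\le CP[\varphi](m(i))\le C(1+\|\Sigma_S\|)^2\|\varphi\|_1 .
\]
Since $V_S$ has a bounded density with compact support, integrating this over a box in $\R^S$ gives the same bound for $\E_SP[\varphi](\Sigma_x)$. Now use $P[\varphi]\le1$ and \eqref{weak}.
\end{proof}

In particular, a weak limit $\varkappa$ on $\R$ of laws of self-energies is absolutely continuous. Approximating $\rho$ in $L^1$ by uniformly bounded continuous functions, we see that $\E P[\rho](\Sigma_x)$ then converges to $\int\rho\,d\varkappa$. In the same way, (C) implies
\begin{equation}\label{intensity}
\frac1n\sum_xP[\rho](\Sigma_x(z_n))\to\int\rho\,d\varkappa\quad\text{in probability.}
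\end{equation}

\section{Poisson approximation}\label{sec:poisson}

\begin{proof}[Proof of Proposition~\ref{pro:crit}]
Let $\alpha_{n,k}$ be the $k$-th factorial moment measure of $\nu_n$. Take a finite sum $f=\sum_lc_lP_{w_l}$ with $c_l\ge0$ and $w_l$ in the given dense set. Put $z_l=E+w_l/n$ and $M=\pi^{-1}\sum_lc_l\im G(z_l)$. The eigenvalues of $M/n$ are $f(n(E_j-E))$. Expressing their $k$-th elementary symmetric function by principal minors, we get
\begin{equation}\label{minors}
\int f^{\otimes k}\,d\alpha_{n,k}=\frac{n!}{(n-k)!\,n^k}\;\E\det M|_S ,
\end{equation}
where $S$ is a uniform set of $k$ vertices. Since $f\le C_fP_i$ and the determinant is monotone on positive matrices, \eqref{minami} gives
\begin{equation}\label{minorbound}
\E_S\det M|_S\le(C_f\|\rho\|_\infty)^k .
\end{equation}

Fix $z=z_l$ and split $G|_S=\mathsf D+\mathsf O$ into its diagonal and off-diagonal parts. By (T) and \eqref{weak},
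\[
\Sigma_S-\diag(\Sigma_x)_{x\in S}=\mathsf D^{-1}\mathsf O\,(G|_S)^{-1}=o(1/n)\quad\text{in probability.}
\]
Let $\Sigma^0$ be the diagonal part of $\Sigma_S$ and $G^0=(V_S-\Sigma^0)^{-1}$. For each $\epsilon>0$, the event that $\|\Sigma_S-\Sigma^0\|\le\epsilon\im z$ for all $z=z_l$ has probability $1-o(1)$ and does not depend on $V_S$. On this event the resolvent identity and \eqref{ward} yield, for all vectors $v$,
\[
|\langle v,(G|_S-G^0)v\rangle|\le\epsilon\,\langle v,\im G|_S\,v\rangle^{1/2}\langle v,\im G^0\,v\rangle^{1/2}.
\]
So $\im G|_S$ and $\im G^0$ agree as quadratic forms up to a factor $1+O(\epsilon)$, uniformly in $V_S$. Therefore
\[
\E_S\det M|_S=(1+O(\epsilon))\prod_{x\in S}\sum_lc_lP[\rho](\Sigma^0_{xx}(z_l)).
\]
By Harnack's inequality we may replace $\Sigma^0_{xx}$ by $\Sigma_x$, at the cost of an error that tends to zero in probability. The complement of the event is negligible by \eqref{minorbound}. Now \eqref{intensity} shows that \eqref{minors} converges to $(D\int f)^k$.

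Comparing coefficients in the $c_l$, we find $\int P_{w_1}\otimes\dots\otimes P_{w_k}\,d\alpha_{n,k}\to D^k$. The functions $P_w/P_i$ are Poisson kernels of the disc, so they span a dense subspace of $C(\R\cup\{\infty\})$. Together with \eqref{minorbound}, this shows that $\alpha_{n,k}$ converges vaguely to $D^k$ times Lebesgue measure. For continuous $0\le\varphi\le1$ with compact support, \eqref{minorbound} also permits passage to the limit in
\[
\E\prod_j\big(1-\varphi(n(E_j-E))\big)=\sum_k\frac{(-1)^k}{k!}\int\varphi^{\otimes k}\,d\alpha_{n,k}.
\]
The limit is $\exp(-D\int\varphi)$, as claimed. The case $k=1$ gives the convergence of the means.
\end{proof}

\section{The recursion on the tree}\label{sec:tree}

From now on $E$ satisfies \eqref{loc}.

\subsection{The real fixed point}

Let $\Gamma(z)$ be the Green function at the root of the tree in which every vertex has $K$ children. On $\T$, the self-energy $\Sigma_o$ is $z$ plus the sum of $K+1$ independent copies of $\Gamma(z)$. Thus \eqref{loc} and \eqref{weak} show that $\im\Gamma(E+i\eta)\to0$ in probability. Fix a sequence $\eta\downarrow0$ along which the law of $\Gamma(E+i\eta)$ converges to a law $\mu$ on $\R$. For independent $\Gamma_j$ with law $\mu$ and an independent potential $V$, put
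\[
\sigma^*=\sum_{j=1}^K\Gamma_j,\qquad \xi=\sum_{j=1}^{K-1}\Gamma_j,\qquad \zeta=V-E-\xi .
\]
By the tree recursion, $1/(V-E-\sigma^*)$ has law $\mu$. Let $\varkappa$ be the law of $E+\sum_{j=1}^{K+1}\Gamma_j$. By Lemma~\ref{lem:ac}, $D(E)=\int\rho\,d\varkappa$.

\begin{lemma}\label{lem:density}
The densities of $\Gamma_1$, $\xi$ and $\zeta$ are bounded above and below by positive multiples of $\br t^{-2}$.
\end{lemma}

\begin{proof}
The density $q$ of $V-E-\sigma^*$ is bounded, so $\mu$ has the density $\mu(t)=q(1/t)/t^2\le C/t^2$. As a convolution of a bounded and an integrable function, $q$ is continuous. If $V-E-\sigma^*=r$ is large, then some $|\Gamma_j|$ exceeds $|r|/2K$. Hence $q(r)\le C/r^2$, and the upper bounds follow.

We claim that $q(0)>0$. The law $\mu$ is stationary for the Markov chain $r\mapsto1/(\zeta-r)$, which is the projective action of
\[
M_\zeta=\begin{pmatrix}0&1\\-1&\zeta\end{pmatrix}.
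\]
As in the one-dimensional Anderson model, these matrices generate a noncompact group that preserves no finite set of directions. By Furstenberg's theorem \cite[Ch.~II]{BL}, the stationary law is unique. Next,
\[
q(r)=\E\,\mu(\zeta-r)=\E\big[(\zeta-r)^{-2}q(1/(\zeta-r))\big],
\]
so the chain cannot leave $\{q=0\}$. If $q(0)=0$, a Ces\`aro limit of the chain started at $0$ shows that $\mu$ is carried by this set. Then $D(E)=\int q\,d\mu=0$, which contradicts \eqref{loc}.

Thus $\mu(t)\ge c/t^2$ for large $|t|$, and so $\mu*\mu\ge c\br t^{-2}$ everywhere. Such a bound survives convolution with any probability measure. Since $K\ge2$, it holds for $q$, hence for $\mu$, and hence for $\xi$ and $\zeta$.
\end{proof}

\subsection{The transfer operator}

Consider the random M\"obius map $\Psi$ and the operator $T$ given by
\[
\Psi(\sigma)=\xi+\frac1{V-E-\sigma},\qquad Tu(t)=\E\big[|\Psi'(t)|^{1/2}u(\Psi(t))\big].
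\]
Here $|\Psi'(\sigma)|^{1/2}=|V-E-\sigma|^{-1}$.

\begin{lemma}\label{lem:eigen}
There is a function $u$ with $KTu\le u$ such that $v(t)=\br tu(t)$ is strictly positive and H\"older continuous on the circle $\R\cup\{\infty\}$.
\end{lemma}

\begin{proof}
\emph{Step 1: existence of an eigenfunction.} Let $\mathcal X$ be the space of $u$ for which $\br tu(t)$ is continuous on the circle, with norm $\sup\br t|u(t)|$. Write $\bar u(t)=\E u(t+\xi)$ and $u^\sharp(r)=|r|^{-1}\bar u(1/r)$. Then
\[
Tu(t)=\E u^\sharp(V-E-t).
\]
If $\|u\|\le1$, then $\bar u$ and $u^\sharp$ are $O(\br t^{-1})$ by Lemma~\ref{lem:density}. Moreover, $\br tTu(t)\to\bar u(0)$ at infinity. So $T$ is bounded and strongly positive on $\mathcal X$.

We show that $T^2$ is smoothing. The Fourier transform of $\bar u$ is a product of two $L^2$ functions, so it is bounded in $L^1$. For $|k|\ge1$ and all $k'$, van der Corput's lemma gives
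\[
\Big|\int_{\delta<|r|<1/\delta}e^{ikr+ik'/r}\frac{dr}{|r|}\Big|\le C\delta^{-7/2}|k|^{-1/2}.
\]
Indeed, if $|k'|\le\delta^2|k|/2$, the first derivative of the phase is at least $|k|/2$ in modulus, and otherwise the second is at least $\delta^5|k|$. The same bound thus holds for the Fourier transform of $u^\sharp$ restricted to $\delta<|r|<1/\delta$. The rest of $u^\sharp$ has $L^2$ norm $O(\delta^{1/2})$. Choosing $\delta=N^{-1/8}$ and using $\rho\in L^1\cap L^2$, we obtain
\[
\|\widehat{Tu}\|_{L^2(|k|>N)}\le CN^{-1/16}.
\]
Hence the Fourier transform of $u_1=\overline{Tu}$ obeys the same bound in $L^1$, and $u_1$ is uniformly H\"older continuous. Now
\[
\br tT^2u(t)=\E\Big[\frac{\br t}{|V-E-t|}\,u_1\Big(\frac1{V-E-t}\Big)\Big].
\]
For large $|t|$ this is H\"older continuous in $1/t$, because $V$ is bounded. For bounded $t$ it is H\"older continuous in $t$: the integrand is bounded, the event $|V-E-t|<\delta$ has probability $O(\delta)$, and outside it the H\"older constant is $O(\delta^{-C})$.

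So $T^2$ is compact. By the Krein--Rutman theorem it has a positive eigenfunction $u$, unique up to a factor. Hence $Tu=\lambda u$ with $\lambda>0$, and $u$ has the stated regularity. It remains to prove $K\lambda\le1$.

\emph{Step 2: a bound on resonances.} Let $M_L$ be a product of $L$ independent copies of $M_\zeta$, and let $e_t=(t,1)/\br t$. We claim that
\begin{equation}\label{resonance}
\inf_t\p(|M_Le_t|<1)\le K^{-L}.
\end{equation}
At $z=E+i\eta$, let $\Gamma_y$ be the Green function at the root of the subtree of $y$. Put $h(\sigma)=\im\sigma/\br\sigma^2$. For $y$ at depth $L$ the recursion gives
\[
h(\Gamma_o)\ge J_y\,h(\Gamma_y),\qquad J_y=\frac{\br{\Gamma_y}^2}{\br{\Gamma_o}^2}\prod_{o\preceq x\prec y}|\Gamma_x|^2 .
\]
Fix $\beta\in(0,1)$. Choose $h_0>0$ and events $B_y$ of probability $\beta$ that lie between $\{h(\Gamma_y)>h_0\}$ and $\{h(\Gamma_y)\ge h_0\}$, randomizing independently in case of an atom. At depth $L$ they are independent, and $B_y\cap\{J_y>1\}\subset B_o$. Hence
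\[
\beta\ge K^L\,\p(B_y,\,J_y>1)-K^{2L}\beta^2 .
\]
Let $\eta\downarrow0$. Given $B_y$, the variable $\Gamma_y$ converges in law along a subsequence to a real variable $t$. The side branches of the path are independent of $B_y$ and $\Gamma_y$. So $J_y$ converges in law to $|M_Le_t|^{-2}$, with $M_L$ independent of $t$. Dividing by $\beta$ and letting $\beta\downarrow0$ proves \eqref{resonance}.

\emph{Step 3: conclusion.} For $M\in SL_2(\R)$, a unit vector $e$ and independent copies $\zeta_1,\zeta_2,\zeta_3$ of $\zeta$, we show
\begin{equation}\label{three}
\p(|MM_{\zeta_1}M_{\zeta_2}M_{\zeta_3}e|<1)\ge c/\|M\| .
\end{equation}
We use the lower bound of Lemma~\ref{lem:density} three times.

With probability at least $c$ we have $M_{\zeta_3}e=a(t,1)$ with $|a|\le2$ and $|t|\le4$. Then $M_{\zeta_2}(t,1)=(1,r)$, where $r=\zeta_2-t$ has density at least $c\br r^{-2}$.

Let $N=MM_{\zeta_1}$ and $d=|N(0,1)|=|M(1,\zeta_1)|$. With probability at least $c$, $\zeta_1$ is bounded and $d\ge\max\{4,\|M\|/4\}$. To see this, take $\zeta_1\in[64,65]$ if $\|M\|\le16$, and otherwise take $\zeta_1$ in a suitable part of $[-1,1]$ of length at least $c$.

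Since $\det N=1$, we have $|N(1,r)|^2=d^{-2}+d^2(r-r_0)^2$ with $|r_0|\le\|N\|/d\le C$. So $|N(1,r)|<1/2$ on a bounded interval of length at least $c/\|M\|$. This proves \eqref{three}.

From \eqref{resonance} and \eqref{three} we get $\E\|M_L\|^{-1}\le CK^{-L}$. On the other hand,
\[
\lambda\bar u(t)=\E\big[|\zeta-t|^{-1}\bar u(1/(\zeta-t))\big]\qquad\text{and}\qquad\bar u\asymp\br t^{-1}.
\]
Iteration gives $\lambda^L\le C\,\E|M_Le_t|^{-1}$ for all $t$. The average of $|Me|^{-1}$ over unit vectors $e$ is at most $C_\epsilon\|M\|^{-1+\epsilon}$. By Jensen's inequality, $\lambda^L\le C_\epsilon K^{-(1-\epsilon)L}$ for all $L$ and $\epsilon\in(0,1)$. Thus $K\lambda\le1$.
\end{proof}

\subsection{The Lyapunov function}

Let $\chi(b)=b\sqrt{1+\ln(1/b)}$ for $b\le1$ and $\chi(b)=1$ for $b\ge1$. This function is concave and nondecreasing. For bounded $b$ and $\delta\le1$ it satisfies $\chi(\delta b)\le C\delta^{1/2}\chi(b)$.

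\begin{lemma}\label{lem:F}
There is a function $F(\sigma,s)$ on $\overline{\C_+}\times[0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] $F(\sigma,s)\asymp\chi(s/\br\sigma)$, and $F$ is concave and nondecreasing in $s$. In particular, it is subadditive in $s$.
\item[(ii)] $|F(\sigma',s)-F(\sigma,s)|\le C|\sigma-\sigma'|^\gamma F(\sigma,s)$ if $|\sigma-\sigma'|\le1$.
\item[(iii)] $F(\sigma,0.6s)\le\frac34F(\sigma,s)$ if $s\le1$.
\item[(iv)] If $0<s^2\le\im\sigma$ and $\ell=1+\ln(\br\sigma/s)$, then
\[
K\,\E F\big(\Psi(\sigma),|\Psi'(\sigma)|^{1/2}s\big)\le(1-c\ell^{-2})F(\sigma,s).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We extend $u$ to $\C_+$ in two ways:
\[
f_0(\sigma)=\frac12\int\frac{u(t)}{|t-\sigma|}\,dt,\qquad f_1(\sigma)=\exp P[\ln u](\sigma).
\]
Both functions satisfy
\begin{equation}\label{super}
K\,\E\big[|\Psi'(\sigma)|^{1/2}f(\Psi(\sigma))\big]\le f(\sigma).
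\end{equation}
For $f_0$, substitute $t\mapsto\Psi(t)$ and use $|\Psi(t)-\Psi(\sigma)|=|t-\sigma||\Psi'(t)\Psi'(\sigma)|^{1/2}$. For $f_1$, the expression in brackets equals $\exp P[\ln(|\Psi'|^{1/2}u\circ\Psi)](\sigma)$, by M\"obius invariance of harmonic measure. Then use the inequality $\E\exp P[\ln Y]\le\exp P[\ln\E Y]$, which follows from Jensen's inequality.

Pass to the disc by $\omega=(\sigma-i)/(\sigma+i)$, so that $4h(\sigma)=1-|\omega|^2$. The function $\tilde v=\br\sigma f_1=\exp P[\ln v]$ is a positive H\"older continuous extension of $v$ to the closed disc. Moreover,
\[
\br\sigma f_0=\frac{\tilde v(\omega)}2\int_0^{2\pi}\frac{d\theta}{|e^{i\theta}-\omega|}+\frac12\int_0^{2\pi}\frac{v(e^{i\theta})-\tilde v(\omega)}{|e^{i\theta}-\omega|}\,d\theta .
\]
The first integral is a complete elliptic integral. It equals $-2\ln(1-|\omega|^2)$ plus a H\"older continuous function. The second integral is H\"older continuous: to compare two points at distance $\delta$, split it at $|e^{i\theta}-\omega|=2\delta$, and both parts are $O(\delta^\gamma)$. Therefore $\kappa=f_0/f_1+\ln h$ is H\"older continuous on the closed disc.

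With $A=2+\sup|\kappa|$ and $\beta=\min\{1,s/\br\sigma\}$, define
\[
\Lambda=A+\kappa(\sigma)+2\ln(1/\beta),\qquad F=\beta\,\tilde v(\sigma)\sqrt\Lambda .
\]
Since $\Lambda\ge2$, properties (i)--(iii) follow directly.

Let $0<s^2\le\im\sigma$. Then $F=F_1\sqrt\Lambda$, where
\[
F_1=sf_1,\qquad F_1\Lambda=sf_0+sf_1\big(A+\ln(\im\sigma/s^2)\big).
\]
Denote by a tilde the values at $(\Psi(\sigma),|\Psi'(\sigma)|^{1/2}s)$. The ratio $\im\sigma/s^2\ge1$ is unchanged by this map. So \eqref{super} gives $K\E\tilde F_1\le F_1$ and $K\E\tilde F_1\tilde\Lambda\le F_1\Lambda$. From the identity $2(\Lambda\tilde\Lambda)^{1/2}=\Lambda+\tilde\Lambda-(\tilde\Lambda^{1/2}-\Lambda^{1/2})^2$ we obtain
\[
K\E\tilde F\le F-\frac K{2\sqrt\Lambda}\,\E\big[\tilde F_1(\tilde\Lambda^{1/2}-\Lambda^{1/2})^2\big].
\]
With probability at least $1/2$ we have $|V-E-\sigma|\asymp\br\sigma$. If in addition $\xi\in[M,2M]$ for a large constant $M$, then $\tilde\beta\asymp\beta/M$. On this event, which has probability at least $c$, we have $\tilde F_1\ge cF_1$ and $1\le\tilde\Lambda-\Lambda\le C$. The last expectation is thus at least $cF_1/\Lambda$. Since $\Lambda\asymp\ell$, (iv) follows.
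\end{proof}

Where $\ell>\Theta$ we have $F\le Ce^{-\Theta/2}$. So, for every $\Theta\ge1$,
\begin{equation}\label{cut}
\ell^{-2}F\ge\Theta^{-2}(F-Ce^{-\Theta/2}).
\end{equation}

\section{Graphs with leads}\label{sec:leads}

To attach a \emph{lead} at $x$ means to add $1$ to $W_x$. Fix $z$, with $\eta=\im z$, and weights $0\le U\le\eta+W-\delta_x$. For a lead at $x$ put
\[
g=G(x,x),\qquad\psi=\big(U_y^{1/2}G(x,y)\big)_y .
\]
The \emph{state} $(\sigma,\phi)$ of the lead is defined by
\[
1/g=V_x-E-i-\sigma,\qquad\phi=\psi/g .
\]
It does not depend on $V_x$, and $\|\phi\|^2\le\im\sigma$ by \eqref{ward}. When $F$ or $\ell$ is applied to a state, the argument is $(\sigma,\|\phi\|)$. We also write
\[
b=\frac{\|\phi\|}{\br\sigma},\qquad\tau=\frac1{\sigma+i}=\frac g{(V_x-E)g-1},\qquad\tau^*=\frac1{\sigma^*+i}.
\]
Since $|g|\asymp\br\sigma^{-1}$, we have $b\asymp\|\psi\|$, and $\tau$ is a Lipschitz function of $g$. Distances between laws are Kantorovich ($W_1$) distances.

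\subsection{Adding one vertex}

Take $K$ leads at distinct vertices $x_j$, with $U\le\eta+W-\sum_j\delta_{x_j}$ and states $(\sigma_j,\phi_j)$. Remove these leads and replace each $V_{x_j}$ by a fresh copy $V_j'$. Then join the $x_j$ to a new vertex $x$, which carries a fresh potential, a lead and a weight $U_x\le\eta$. Let $(\sigma,\phi)$ be the state of the new lead, and let $\E'$ denote expectation over the fresh potentials. Put
\[
\Gamma_j=\frac1{V_j'-E-\sigma_j},\qquad\hat\sigma=\sum_j\Gamma_j,\qquad\hat\phi=\sum_j\Gamma_j\phi_j ,
\]
and let $\delta=\min\{1,|z-E|+\max_{i\ne j}|G(x_i,x_j)|\}$.

\begin{lemma}\label{lem:step}
\begin{itemize}
\item[(a)] Outside an event of conditional probability $C\delta^{1/4}$,
\[
|\sigma-\hat\sigma|\le C\delta^{1/2},\qquad\|\phi-\hat\phi\|\le C\delta^{1/2}\textstyle\sum_jb_j+U_x^{1/2}.
\]
\item[(b)] We have $b\le CU_x^{1/2}+\mathcal A\sum_jb_j$ with $\E'\mathcal A^2\le C$. This remains true for any bounded modification of the operator that is supported on $x$ and boundedly many vertices $x_j$ with leads, as long as their potentials are resampled, $W$ stays nonnegative and $x$ carries a lead.
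\item[(c)] $\E'F(\sigma,\|\phi\|)\le\E'F(\hat\sigma,\|\hat\phi\|)+C\delta^\gamma\sum_j\chi(b_j)+C\chi(U_x^{1/2})$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\mathbf g=(G(x_i,x_j))_{i,j}$ and $\mathbf d=\diag(V_j'-V_{x_j}+i)$. Let $G'$ be the resolvent just before $x$ is attached. Its rows at the $x_j$ are obtained from those of $G$ by applying $(1+\mathbf g\mathbf d)^{-1}$. Moreover,
\[
\sigma=z-E+\sum_{i,j}G'(x_i,x_j).
\]
The coordinate of $\phi$ at $x$ is $U_x^{1/2}$, and the others are $U_y^{1/2}\sum_jG'(x_j,y)$.

The off-diagonal entries of $1+\mathbf g\mathbf d$ are $O(\delta)$, and the diagonal entries are $g_j(V_j'-E-\sigma_j)$. These are at least $\delta^{1/4}$ in modulus, except with probability $C\delta^{1/4}$. Then $(1+\mathbf g\mathbf d)^{-1}=\diag(\Gamma_j/g_j)+O(\delta^{1/2})$, and (a) follows.

(b) Let $\tilde G$ be the new resolvent. By the resolvent identity, on the old vertices
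\[
\tilde G(x,\cdot)=\sum_jc_jG(x_j,\cdot),\qquad|c_j|\le C\Big(1+\sum_l|\tilde G(x,x_l)|\Big).
\]
Because of the lead at $x$, \eqref{ward} gives $|\tilde G(x,x_l)|^2\le\im\tilde G(x_l,x_l)$. The mean of the right side is bounded, by \eqref{minami}.

(c) We may assume that $\delta$ is small. Outside the exceptional event, use (a) and Lemma~\ref{lem:F}(i), (ii). On it, use $\chi(\mathcal Ab)\le(1+\mathcal A)\chi(b)$, part (b) and the Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:average}
Suppose that the pairs $(\sigma_j,\|\phi_j\|)$ are independent with a common law $\Pi$. Suppose also that the law of $\tau_j$ is within distance $\delta\le1$ of that of $\tau^*$. Then
\[
\E F(\hat\sigma,\|\hat\phi\|)\le\int(1+C\delta^\gamma-c\ell^{-2})F\,d\Pi-\Delta,
\]
where
\[
\Delta=\E\Big[\sum_jF(\hat\sigma,|\Gamma_j|\|\phi_j\|)-F(\hat\sigma,\|\hat\phi\|)\Big].
\]
The expression in brackets is nonnegative.
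\end{lemma}

\begin{proof}
Nonnegativity is subadditivity of $F$. Fix the first state, and for $y\in\overline{\C_+}$ let $\Phi(y)=\E'F(y+\Gamma_1,|\Gamma_1|\|\phi_1\|)$. We have
\[
\frac{|\Gamma_1|\|\phi_1\|}{\br{y+\Gamma_1}}=\mathcal Ab_1,\qquad\mathcal A=\frac{\br{\sigma_1}}{\br y\,|V_1'-E-\sigma_1+(y+i)^{-1}|}.
\]
If $\br{\sigma_1}$ is large, then $\mathcal A\le C$. Otherwise $\E'\mathcal A^2\le C$, because $\im(y+i)^{-1}\le-\br y^{-2}$. Thus $\Phi\le C\chi(b_1)$, and Lemma~\ref{lem:F}(ii) gives
\[
|\Phi(y)-\Phi(y')|\le C\min\{1,|y-y'|\}^\gamma\chi(b_1).
\]
For $l\ge2$ write $\Gamma_l=\tau_l/((V_l'-E+i)\tau_l-1)$. The denominator is at least $\delta^{1/4}$ in modulus, except with probability $C\delta^{1/4}$. Coupling $\tau_l$ with $\tau^*$ therefore couples $\sum_{l\ge2}\Gamma_l$ with $\xi$ so that
\[
\E\min\Big\{1,\Big|\sum_{l\ge2}\Gamma_l-\xi\Big|\Big\}\le C\delta^{1/4}.
\]
Finally, Lemma~\ref{lem:F}(iv) bounds $K\,\E\Phi(\xi)$.
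\end{proof}

\subsection{Tree-like neighbourhoods}

\begin{lemma}\label{lem:local}
Let $\eta$ be small, $|z-E|\le C\eta$ and $R=\lceil\ln^4(1/\eta)\rceil$. Consider a lead at a vertex $o$ whose $(R+1)$-neighbourhood is the rooted tree with $K$ children per vertex and contains no other lead. Then there is a copy of $\sigma^*$ with
\[
\E|\tau-\tau^*|\le C\eta^{1/3}.
\]
It is a function of the potentials in this neighbourhood other than $V_o$, and of independent auxiliary variables.
\end{lemma}

\begin{proof}
Extend the neighbourhood by one level, and put there independent variables $\Gamma^*_y$ with law $\mu$. Moving towards the root, let $\sigma_y^*$ be the sum of $\Gamma^*$ over the children of $y$, and let $\Gamma_y^*=1/(V_y-E-\sigma^*_y)$. For $1\le L\le R+1$, let $\mathcal T_L$ be the tree cut at depth $L$, with a lead at $o$ and with $-\sigma_y^*$ added to the potential at depth $L$.

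At the real energy $E$, the self-energy $\sigma$ of the lead in $\mathcal T_L$ is $\sigma_o^*$, and
\[
|G(o,y;E)|\asymp u(\sigma_o^*)\prod_{o\prec x\preceq y}|\Gamma_x^*|.
\]
For $y$ at depth $l$, the right side has mean $\E\,T^lu(\sigma^*)\le CK^{-l}$. Hence $\E\|G(E)\delta_o\|_1\le CR$. By \eqref{shift}, the variable $\tau_L$ of $\mathcal T_L$ at $z$ satisfies
\begin{equation}\label{treeclose}
\E|\tau_L-\tau^*|\le C\,\E\min\{1,\eta\|G(E)\delta_o\|_1^2\}\le C\eta^{1/2}R\le C\eta^{1/3}.
\end{equation}

On $\mathcal T_L$ let $U=\eta$ on the last two levels and $U=0$ elsewhere. Let $\MM_L$ be the mean of $F$ at the state of the root. For $L\ge2$, the system $\mathcal T_L$ arises by adding a vertex to $K$ independent copies of $\mathcal T_{L-1}$. Lemmas~\ref{lem:step} and \ref{lem:average}, together with \eqref{treeclose} and \eqref{cut} for $\Theta=R^{1/3}$, give
\[
\MM_L\le(1-c\Theta^{-2})\MM_{L-1}+Ce^{-\Theta/2}.
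\]
Thus $\MM_{R+1}\le Ce^{-cR^{1/3}}\le\eta^2$. (The exponent $1/3$ also occurs at criticality for the reinforced jump process \cite{Rap}.)

Let $\varphi$ be the restriction to depth at most $R$ of the vector $G(z)\delta_o$ of $\mathcal T_{R+1}$. On the actual graph, $(H-iW-z)\varphi-\delta_o$ has norm at most $C\eta^{-1/2}b$, where $b$ refers to $\mathcal T_{R+1}$. The two values of $G(o,o;z)$ therefore differ by at most $C\eta^{-3/2}b$, which has mean $O(\eta^{1/2})$. Combine this with \eqref{treeclose}.
\end{proof}

\subsection{Random graphs with leads}

We fix $w\in\C_+$ and the parameters
\[
m=2\lceil n^{1/100}\rceil,\quad k_*=\lceil\ln^4n\rceil,\quad\eta_0=e^{-(\ln n)^{1/5}},\quad\varepsilon=e^{-(\ln n)^{1/6}}.
\]
Every positive power of $\varepsilon$ is smaller than every power of $1/\ln n$, and every positive power of $\eta_0$ or $1/m$ is smaller than $\varepsilon$, for large $n$.

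For $0\le k\le3k_*$ we define a random network $\NN_k$. It has $n-k$ vertices with $K+1$ half-edges each. Of the half-edges, $m+k(K-1)$ are chosen uniformly, labelled $0,1,2,\dots$, and called \emph{ports}. The others are matched uniformly, with loops and multiple edges allowed. Port $j$ contributes one lead at its vertex $x_j$. We use two choices of weights:
\[
\text{(A)}\quad U\equiv\eta,\qquad\qquad\text{(B)}\quad U=\delta_{x_0}.
\]
In case (B) we have $\psi_j=G(x_j,x_0)$.

Let $\Pi_k$ be the empirical law of the states of the ports $j\ge1$. Let $\Delta_k$ be the quantity $\Delta$ of Lemma~\ref{lem:average} for $K$ independent samples from $\Pi_k$. Let $\BB_k$ be the distance between the empirical law of all the $\tau_j$ and the law of $\tau^*$. For a large constant $C_1$ put
\[
\Omega_k=\{\BB_k\le\varepsilon+C_1k/m\},\qquad\MM_k=\E\Big[1_{\Omega_k}\int F\,d\Pi_k\Big].
\]

\begin{lemma}\label{lem:mass}
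Let $z=E+tw$ with $1/n\le t\le2\eta_0$. Let $\mathsf s=\chi(\eta^{1/2})$ in case (A) and $\mathsf s=1/n$ in case (B). For large $n$ and $k<3k_*$,
\begin{equation}\label{recursion}
\MM_k\le(1-c\ln^{-2}n)\MM_{k+1}-\E[1_{\Omega_{k+1}}\Delta_{k+1}]+C\mathsf s .
\end{equation}
In particular, $\MM_k\le C\mathsf s\ln^2n$ for $k\le2k_*$.
\end{lemma}

\begin{proof}
By exchangeability, $\MM_k$ is the mean of $1_{\Omega_k}F$ at port $1$. Let $x$ be the vertex of this port. There are three cases for its other $K$ half-edges.
\begin{enumerate}
\item All are matched to other vertices. Conditionally on this, $\NN_k$ can be obtained from $\NN_{k+1}$ by choosing $K$ distinct ports other than $0$ uniformly, resampling their potentials and joining them to $x$.
\item One is a port other than $0$, and the rest are matched to other vertices. This has probability $O(m/n)$. Conditionally, $\NN_k$ can be obtained from $\NN_{k+1}$ by choosing $K+1$ ports in the same way, resampling, joining $K-1$ of them to $x$ and joining the last two to each other.
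\item Otherwise $x$ carries a loop, port $0$, or two further ports. This has probability $O(1/n+m^2/n^2)=O(1/n)$.
\end{enumerate}
Since $F$ is bounded, case (3) contributes $O(1/n)$. So does the event that two chosen ports share a vertex.

In cases (1) and (2) we have $\Omega_k\subset\Omega_{k+1}$. To see this, consider in both networks the matrix $(G(x_i,x_j))$ indexed by their common ports. By \eqref{ward} both matrices have norm at most $1$, and their difference has bounded rank. So it has bounded trace norm, and the diagonal entries differ by $O(1)$ in total. Hence $|\BB_k-\BB_{k+1}|\le C_1/m$.

By Lemma~\ref{lem:step}(b), case (2) contributes at most $C(m/n)(\MM_{k+1}+\mathsf s)$.

In case (1), condition on $\NN_{k+1}$ in the event $\Omega_{k+1}$ and apply Lemma~\ref{lem:step}(c). By \eqref{ward}, $\sum_j|G(x_i,x_j)|^2\le1$ for each port $i$. Given any one of the chosen ports, the mean of $\delta^2$ is thus at most $C/m+C\eta_0^2$. The error terms therefore contribute at most $C\varepsilon^\gamma\int F\,d\Pi_{k+1}+C\mathsf s$. In the main term we may sample the ports independently, at the cost of a factor $1+C/m$. Lemma~\ref{lem:average} now applies with distance $2\varepsilon$. Using \eqref{cut} with $\Theta=4\ln n$ and $\varepsilon^\gamma=o(\ln^{-2}n)$, we obtain \eqref{recursion}.

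The last claim follows by iterating \eqref{recursion} up to $3k_*$.
\end{proof}

Next we show that the restriction to $\Omega_k$ is harmless on the scale of the eigenvalue spacing.

\begin{lemma}\label{lem:boot}
Let $z=E+w/n$. Uniformly in $k\le2k_*$, we have $\p(\BB_k>\varepsilon)\to0$. Moreover, there are independent copies $\sigma_j^*$ of $\sigma^*$, independent of the potentials at the ports, such that $\sigma_j-\sigma_j^*\to0$ in probability for each fixed $j$.
\end{lemma}

\begin{proof}
Let $z_l=E+2^lw/n$ for $0\le l\le l_*$, where $l_*$ is the least integer with $2^{l_*}/n\ge\eta_0$. At $z_{l_*}$, the radius in Lemma~\ref{lem:local} is $R=O((\ln n)^{4/5})$. The $(R+1)$-neighbourhoods of the ports are therefore disjoint trees, except with probability $O(m^2K^{2R}/n)=O(n^{-1/2})$. The lemma provides the $\sigma^*_j$, with $\E|\tau_j(z_{l_*})-\tau_j^*|\le C\eta_0^{1/3}$. The empirical law of the $\tau_j^*$, which lie on a circle, has mean distance $O(m^{-1/2})$ from their law. So $\E\BB_k(z_{l_*})\le C\eta_0^{1/3}$.

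Let $d_l$ be the average over the ports of $|\tau_j(z_{l-1})-\tau_j(z_l)|$. By \eqref{shift}, each term is at most $Cb_j^2\le C\chi(b_j)$, where $b_j$ refers to case (A) at $z_l$. Lemma~\ref{lem:mass} gives
\[
\E\big[d_l\,;\,\BB_k(z_l)\le\varepsilon\big]\le C\eta_0^{1/3}.
\]
By Markov's inequality, two statements hold outside an event of probability $C\eta_0^{1/3}\varepsilon^{-1}\ln^2n=o(1)$. First, $\BB_k(z_{l_*})\le\varepsilon/2$. Second, for every $l$, the bound $\BB_k(z_l)\le\varepsilon$ implies $d_l\le\varepsilon/(2l_*)$. Downward induction on $l$ then yields $\BB_k(z_0)\le\varepsilon$ and $\sum_ld_l\le\varepsilon$. By exchangeability, $\tau_j(z_0)-\tau_j^*\to0$ in probability.
\end{proof}

In case (B), Lemma~\ref{lem:mass} bounds the Green function only by $n^{-1}\ln^2n$. The improvement to $o(1/n)$ comes from the term $\Delta$, which records cancellations between branches.

\begin{lemma}\label{lem:floor}
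Let $z=E+w/n$. There is a sequence $k=k(n)\le2k_*$ such that $nG(x_1,x_0;z)\to0$ in probability in $\NN_k$.
\end{lemma}

\begin{proof}
We use case (B), in which the $\phi_j$ are complex numbers. Summing \eqref{recursion} over $0\le k<k_*$ and using $\MM_{k_*}\le Ck_*/n$, we find $1\le k\le k_*$ with
\begin{equation}\label{smallgain}
\E[1_{\Omega_k}\Delta_k]\le C/n .
\end{equation}
Choose $\sigma_J\in\R$ and $r>0$ such that $V-E-\sigma_J$ exceeds $r$ with positive probability and lies below $-r$ with positive probability. Put
\[
J=\{|\sigma-\sigma_J|\le r/100\},\quad t=n^{-1}(\ln n)^{-1/4},\quad p=\Pi_k(\sigma\in J,\ t<b\le n^{-1/2}).
\]

Suppose the first two sampled states lie in the set defining $p$. Then $\Gamma_1$ is bounded and within angle $0.011$ of the positive axis with probability at least $c$, and the same is true for the negative axis. So with probability at least $c$ all $\Gamma_j$ are bounded, and $y_j=\Gamma_j\phi_j$ satisfy $\re y_1\bar y_2\le0.02|y_1y_2|$. If, say, $|y_2|\le|y_1|$, this gives $|y_1+y_2|\le|y_1|+0.6|y_2|$. By subadditivity and Lemma~\ref{lem:F}(iii), the bracket defining $\Delta$ is then at least $\frac14F(\hat\sigma,|y_2|)\ge c\chi(t)$. Hence
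\[
\Delta_k\ge cp^2\chi(t)\ge cp^2n^{-1}(\ln n)^{1/4}.
\]
By \eqref{smallgain} and Lemma~\ref{lem:boot}, $p\to0$ in probability. The event $b_1>n^{-1/2}$ has probability $o(1)$ by Lemmas~\ref{lem:mass} and \ref{lem:boot}. We conclude that
\begin{equation}\label{restricted}
\p(\sigma_1\in J,\ b_1>t)\to0\quad\text{in }\NN_k .
\end{equation}

One further step removes the restriction to $J$. Build $\NN_k$ from $\NN_{k+1}$ as in case (1) above, and number the randomly chosen ports $1,\dots,K$. With probability $1-o(1)$ we have $\delta\le n^{-1/1000}$ and $\sum_jb_j\le n^{-1}\ln^3n$. By Lemma~\ref{lem:step}(a), the new state satisfies $\sigma=\hat\sigma+o(1)$ and $\phi=\hat\phi+o(t)$ in probability.

Suppose that $n\phi_1$ does not tend to zero in probability. Then there are $\epsilon,M>0$ such that, along a subsequence, the event
\[
\mathcal E=\Omega_{k+1}\cap\{|\phi_1|>\epsilon/n,\ |\sigma_1|\le M\}
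\]
has probability bounded below. Condition on $\mathcal E$. Then $\im\sigma_1\to0$. Given the network and the first port, the law of $\sum_{j\ge2}\Gamma_j$ is close to that of $\xi$, whose density is positive everywhere. So, with probability bounded below, $\hat\sigma$ lies in the disc concentric with $J$ of half its radius.

On the other hand, changing $V_1'$ by $h$ changes $\hat\phi$ by at least $c|h|\epsilon/(n(1+M)^2)$. Since $nt\to0$, the probability that $|\hat\phi|\le Ct$ tends to zero for every $C$. This contradicts \eqref{restricted}. Hence $n\phi_1\to0$ in $\NN_{k+1}$, and $|G(x_1,x_0)|\le|\phi_1|$ completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:rrg}: removing the leads}

The configuration model is simple with probability bounded below, and it is then uniform \cite{Bol}. So it suffices to prove (T) and (C) for this model.

Take $k$ from Lemma~\ref{lem:floor} and remove all leads of $\NN_k$. Join the first $m-2k$ ports in pairs $(0,1),(2,3),\dots$, and attach the remaining $k(K+1)$ ports to $k$ new vertices. The result is the configuration model on $n$ vertices, conditioned on having no edges among the new vertices. This condition has probability $1-o(1)$. Given the graph, $x_0$ and $x_2$ are within $o(1)$ in total variation of independent uniform vertices. The estimates below hold with probability $1-o(1)$; in particular, the vertices $x_j$ are distinct.

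Let $\mathbf g$ and $\mathbf G$ be the resolvents at $E+w/n$ of the network and of the closed graph, restricted to the vertices $x_j$. By the Schur complement formula,
\[
\mathbf G^{-1}=\mathbf g^{-1}+B ,
\]
where $B$ is symmetric and block diagonal. A pair has the block $\big(\begin{smallmatrix}i&-1\\-1&i\end{smallmatrix}\big)$, and a new vertex $x$ has the block $i-(V_x-z)^{-1}\mathbf 1\mathbf 1^{\mathsf T}$. Split $\mathbf g=\mathbf g_0+O$ into its diagonal and off-diagonal parts. Lemmas~\ref{lem:mass} and \ref{lem:boot}, the boundedness of $\rho$, and \eqref{weak} give, respectively,
\[
\|O\|\le n^{-0.97},\qquad\|B\|\le n^{0.01},\qquad\|\mathbf G\|\le n^{0.04}.
\]
Hence $Q=(1+\mathbf gB)^{-1}=1-\mathbf GB$ has norm $O(n^{0.05})$. By a Neumann series, the block diagonal matrix $Q_0=(1+\mathbf g_0B)^{-1}$ exists and $\|Q-Q_0\|=O(n^{-0.86})$. With $\mathbf G_0=Q_0\mathbf g_0$ we obtain
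\[
\mathbf G-\mathbf G_0=QOQ_0^{\mathsf T}=Q_0OQ_0^{\mathsf T}+O(n^{-1.7}).
\]
The blocks of $Q_0$ on $\{0,1\}$ and $\{2,3\}$ are tight, because those of $1-\mathbf GB$ are. The entry $(0,2)$ of $\mathbf G_0$ vanishes. By Lemma~\ref{lem:floor} and exchangeability, $nO_{ij}\to0$ in probability for fixed $i,j$. Thus $nG(x_0,x_2)\to0$ in probability, which is (T).

On the diagonal, $G(x_0,x_0)=(\mathbf G_0)_{00}+o(1)$. Inverting the $2\times2$ block and using Lemma~\ref{lem:boot}, we find
\[
\Sigma_{x_0}=E+\sigma_0^*+\frac1{V_{x_1}-E-\sigma_1^*}+o(1)
\]
in probability, and similarly for $x_2$ with the ports $2$ and $3$. So the self-energies at two uniform vertices converge jointly to independent variables with law $\varkappa$. This implies (C). \qed

\appendix

\section{Absence of singular continuous spectrum}

\begin{proof}[Proof of Theorem~\ref{thm:sc}]
First let $E$ satisfy \eqref{loc}. Consider the infinite rooted tree with a lead at the root, $z=E+i\eta$ and $U\equiv\eta$. It arises by adding a vertex to $K$ independent copies of itself. Lemmas~\ref{lem:step}--\ref{lem:local} and \eqref{cut} with $\Theta=4\ln(1/\eta)$ therefore give
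\[
c\ln^{-2}(1/\eta)\,\E F+\Delta\le C\chi(\eta^{1/2}).
\]
In particular, $\p(b>\eta^{1/4})\to0$.

Here the vectors $y_j=\Gamma_j\phi_j$ are orthogonal, so $\|y_1+y_2\|\le\|y_1\|+0.6\|y_2\|$ whenever $\|y_2\|\le\|y_1\|$. With conditional probability at least $c$, all $\Gamma_j$ are bounded and $\|y_j\|\asymp b_j$. As in Lemma~\ref{lem:floor}, it follows that
\[
\Delta\ge c\,\p(t<b\le\eta^{1/4})^2\chi(t).
\]
Taking $t=M\eta^{1/2}$ gives $\limsup_{\eta\downarrow0}\p(b>M\eta^{1/2})\le CM^{-1/2}$. Since $\sigma$ is tight and $\|\phi\|^2=\im\sigma$, the variable $\im\sigma/\eta$ is tight. So are $\im\Gamma/\eta$ and, on $\T$, $\im\Sigma_o/\eta$. The latter is monotone in $\eta$. Hence
\begin{equation}\label{SW}
\lim_{\eta\downarrow0}\eta^{-1}\im\Sigma_o(E+i\eta)<\infty\quad\text{almost surely.}
\end{equation}

For almost every $E$, the limit $D(E)$ exists and $\Gamma(E+i0)$ is almost surely finite and nonzero. The probability $p$ that it is real satisfies $p=p^K$, so $p\in\{0,1\}$. Thus, for almost every $E$ with $D(E)>0$, either $\im\Sigma_o(E+i0)>0$ almost surely or \eqref{SW} holds.

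We finish with the argument of Simon and Wolff \cite{SW}. The singular continuous part of the spectral measure of $\delta_o$ is carried by the set $Z$ of energies at which $\im\Sigma_o(E+i0)=0$ and the limit in \eqref{SW} is infinite. This set does not depend on $V_o$. By Fubini's theorem, $Z\cap\{D>0\}$ is almost surely Lebesgue null, so by spectral averaging it almost surely has no spectral mass. Neither has the complement of $\{D>0\}$, since the mean spectral measure is $D(E)\,dE$. The same holds at every vertex.
\end{proof}

\end{document}
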